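# Martin's conjecture almost everywhere: the measurable Turing-invariant functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the Lebesgue measurable Turing-invariant functions up to null sets. Each is either constant in degree or is the join of the identity with a fixed continuous degree, and every continuous degree occurs. Hence the Lebesgue-measure versions of Part 1 of Martin's conjecture and of Steel's uniformity conjecture are true.

The main step is a superrigidity theorem for an action of $\mathrm{SL}_2(\mathbb Z)\times \mathrm{SL}_2(\mathbb Z)$. It implies that Turing equivalence is not even measure universal. It also yields continuum many pairwise incomparable weakly universal countable Borel equivalence relations, which Thomas had obtained assuming Martin's conjecture. On Turing cones, we prove Part 1 of Martin's conjecture for every Borel function except those whose value is unchanged by joining a random real.

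## 1. Introduction

Andrews and San Mauro [2] showed that the orbit equivalence relations of computable groups acting on the c.e. sets fall into just two classes under computable reducibility. Their work effectivizes the theory of countable Borel equivalence relations. We take up the central problem linking that theory to computability: to determine the definable functions $f:2^\omega\to2^\omega$ that are *Turing invariant*, meaning that $x\equiv_T y$ implies $f(x)\equiv_T f(y)$.

Part 1 of Martin's conjecture says that, on some Turing cone, such a function is constant in degree or satisfies $f(x)\ge_T x$. Steel conjectured that on some cone it is equivalent to a uniformly invariant function. See [7] for a survey.

### Previous results

- Martin's conjecture holds for uniformly invariant functions and for functions with $f(x)\le_T x$ (Steel [15], Slaman and Steel [13]). Part 1 holds for order-preserving functions and for functions preserving Martin's measure (Lutz and Siskind [5]).
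- A 2026 preprint of OpenAI [10] proves that the Turing degrees have no nontrivial order automorphism.
- Steifer [16] proved that if $f$ is Borel, Turing invariant and *countable-to-one*, then for every $p$ we have $f(p\oplus x)\ge_T p$ on a set of $x$ of measure greater than $7/8$. Using Borel determinacy, he deduced that $\equiv_T$ is not a universal countable Borel equivalence relation. This answered a question of Kechris.

Each of these results assumes more than invariance. Our main theorem assumes only invariance and measurability, and it determines the degree of $f(x)$ exactly.

### New results

Let $\lambda$ be Lebesgue measure, to which "a.e." refers. Write $\hat x$ for the graph of $x$ and $\le_e$ for enumeration reducibility, so that $x\le_T y$ iff $\hat x\le_e\hat y$. For $h\in[0,1]^\omega$ put
$$C_h=\{(n,q,q'):q,q'\in\mathbb Q,\ q<h_n<q'\}.$$
The enumeration degrees of the sets $C_h$ are Miller's *continuous degrees*. They properly extend the Turing degrees [9].

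Define
$$J_h(x)=x\oplus\bigoplus_n y_n,\qquad y_n=\text{the binary expansion of }\tfrac12(0.x+h_n).$$
For all but countably many $x$, none of these numbers is a dyadic rational. For such $x$,
$$\widehat{J_h(x)}\equiv_e\hat x\oplus C_h, \tag{1}$$
by operators that do not depend on $x$. So $J_h$ is uniformly order preserving, and in particular Turing invariant, off a countable set.

**Theorem A.** *Let $f:2^\omega\to2^\omega$ be measurable, and Turing invariant on a conull set. Exactly one of the following holds.*

1. *There is $c$ such that $f(x)\equiv_T c$ a.e.*
2. *There is $h\in[0,1]^\omega$ such that $f(x)\equiv_T J_h(x)$ a.e.*

*Moreover, $J_h(x)\le_T J_k(x)$ a.e. if and only if $C_h\le_e C_k$.*

Thus the nonconstant functions, ordered by Turing reducibility a.e., form a copy of the continuous degrees. All of them are above the identity a.e., but not all have the form $x\mapsto x\oplus c$.

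Identify the torus $\mathbb T^4=M_2(\mathbb R/\mathbb Z)$ with $2^\omega$, modulo null sets, by interleaving binary expansions. Let $\mathrm{SL}_2(\mathbb Z)\times\mathrm{SL}_2(\mathbb Z)$ act by $(\gamma,\gamma')x=\gamma x\gamma'^{-1}$.

**Theorem B.** *Let $f:\mathbb T^4\to2^\omega$ be measurable, and countable-to-one on a conull set. Suppose $f(gx)\equiv_T f(x)$ a.e., for each $g\in\mathrm{SL}_2(\mathbb Z)\times\mathrm{SL}_2(\mathbb Z)$. Then $f(x)\equiv_T J_h(x)$ a.e., for some $h$.*

**Corollary C.** *The orbit equivalence relation of $\mathrm{SL}_4(\mathbb Z)$ on $\mathbb T^4$ is not Borel reducible to $\equiv_T$ on any Borel set of positive measure.*

So $\equiv_T$ is not measure universal, and it is not even above all orbit relations of free actions. No determinacy is used. By contrast, Marks [6] proved that recursive isomorphism on $2^\omega$ is measure universal.

**Corollary D.** *If $f$ is a Borel reduction of $\equiv_T$ to itself, then for every $p$ we have $f(p\oplus x)\equiv_T p\oplus x$ for a.e. $x$. In particular, $f(x)\equiv_T x$ a.e.*

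A countable Borel equivalence relation is *weakly universal* if every countable Borel equivalence relation has a countable-to-one Borel homomorphism to it. Thomas [17] derived the next statement from Martin's conjecture. We prove it outright.

**Corollary E.** *There are continuum many weakly universal countable Borel equivalence relations that are pairwise incomparable under Borel reducibility.*

**Theorem F.** *Let $f$ be Borel and Turing invariant. Exactly one of the following holds.*

- (a) *For all $p$ in some cone, $f(p)\ge_T p$, and $f(p\oplus x)\equiv_T f(p)\oplus x$ for a.e. $x$.*
- (b) *For all $p$ in some cone, $f(p\oplus x)\equiv_T f(p)$ for a.e. $x$.*

*Under $\mathsf{ZF+DC+AD}$, Theorems A and F hold for all Turing-invariant functions.*

We do not prove Martin's conjecture itself. By Theorem F, its first part is equivalent to the assertion that every function of type (b) is constant on a cone.

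### Method and credit

Section 3 uses property (T) to show that a nonconstant $f$ is essentially countable-to-one. Section 4 shows that the reductions between values of $f$ along the orbits of one factor are exactly uniform on a large set. Section 5 uses this to compute from a single value $f(x)$ both $x$ and an algorithm for $f$ at almost every other point. Section 6 extracts a continuous degree from these algorithms.

Recursive majority voting over an expanding family of maps is the device of Steifer [16]. He uses it to decode a parameter, and we use it to transport entire values of $f$. The use of commuting actions with spectral gap follows Popa [11]. The combination of property (T) with a profinite action is in the spirit of Ioana [4]. Section 6 builds on ideas of Andrews, Igusa, Miller and Soskova [1].

## 2. Preliminaries

We use the following results.

**(T)** The group $\mathrm{SL}_3(\mathbb Z)\ltimes\mathbb Z^3$ has property (T) [3]. That is, there are a finite symmetric subset $Q$ and $\varepsilon>0$ such that a unitary representation has a nonzero invariant vector whenever it has a unit vector $\xi$ with $\|\gamma\xi-\xi\|<\varepsilon$ for all $\gamma\in Q$.

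**(Cod)** Let $A\subseteq\omega$. Suppose there is an infinite tree $T\subseteq2^{<\omega}$ such that $2^{<\omega}\setminus T\le_e A$ and $A$ is c.e. in every path through $T$. Then $A\equiv_e C_h$ for some $h$ [1].

We write $\Phi(y)$ for the output of a Turing functional with oracle $y$. In a composition of functionals, a computation that queries an undefined bit diverges.

The first lemma is the classical majority argument (see Sacks [12]).

**Lemma 2.1.** *If $B\le_e\hat x\oplus A$ for a set of $x$ of positive measure, then $B\le_e A$.*

*Proof.* By countable additivity and Lebesgue density, a single operator $\Delta$ works for more than half of the $x$ in some cylinder. Then $n\in B$ iff $n\in\Delta(\hat x\oplus A)$ for more than half of the $x$ in that cylinder. This condition can be enumerated from $A$. ∎

**Lemma 2.2.** *Let $f,g$ be Borel maps from a standard probability space to $2^\omega$. Suppose $f$ is injective and $g(x)\le_T f(x)$ a.e. For every $\delta>0$ there is a functional $\Phi$ with $\Phi(f(x))=g(x)$ outside a set of measure less than $\delta$.*

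*Proof.* The least index of a reduction of $g(x)$ to $f(x)$ is a Borel function of $x$, and so by injectivity a Borel function of $f(x)$. Outside a set of measure less than $\delta$, it agrees with a function of a fixed finite number of bits of $f(x)$. Let $\Phi$ read those bits, look up the index in a finite table, and run it. ∎

## 3. Constant or countable-to-one

**Proposition 3.1.** *Let $f$ be as in Theorem A. Either $f$ has constant degree a.e., or $f$ is countable-to-one on a conull set.*

*Proof.* Identify $2^\omega$ with $K=\mathbb Z_2^3$, where $\mathbb Z_2$ denotes the $2$-adic integers. The group $\Gamma=\mathrm{SL}_3(\mathbb Z)\ltimes\mathbb Z^3$ acts on $K$ by computable, measure-preserving affine maps. The action is ergodic because $\mathbb Z^3$ is dense. We may assume that $f$ is Borel and that $f(\gamma x)\equiv_T f(x)$ for all $\gamma\in\Gamma$ and all $x$ in an invariant conull Borel set $K_0$.

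*Step 1. Every finite measure on $K\times K$ invariant under the diagonal action is the sum of a measure on the diagonal and a measure absolutely continuous with respect to $\lambda\otimes\lambda$.*

Use the coordinates $(x,s)$, where $s=x'-x$. The measure is invariant under translation of $x$ by $\mathbb Z^3$, hence by $K$. So it has the form $\lambda\otimes\sigma$.

The measure $\sigma$ is invariant under the closure of $\mathrm{SL}_3(\mathbb Z)$ in $\mathrm{GL}_3(\mathbb Z_2)$. This compact group contains the elementary matrices over $\mathbb Z_2$, so it acts transitively on each set $2^jK\setminus2^{j+1}K$. On each of these sets $\sigma$ is therefore a multiple of $\lambda$. They cover $K\setminus\{0\}$, which proves the claim.

*Step 2. An almost invariant measure.*

Take $Q,\varepsilon$ from (T), and choose $\delta>0$ with $12\delta<\varepsilon^2$. For $\gamma\in Q$, consider the least index computing $f(\gamma x)$ from $f(x)$. Choose $k$ and a Borel set $D\subseteq K_0$ with $\lambda(D)>1-\delta$ such that on $D$ these finitely many indices depend only on $x\bmod 2^k$. Put
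$$F(x)=(x\bmod2^k,\ f(x)).$$
Since $\gamma x\bmod 2^k$ depends only on $x\bmod2^k$, there are Borel maps $\Theta_\gamma$ with
$$F(\gamma x)=\Theta_\gamma(F(x))\qquad(x\in D,\ \gamma\in Q). \tag{2}$$

Disintegrate $\lambda=\int\lambda_y\,d\nu(y)$ over $F$. For a Borel set $A$, let
$$\mu_A=\int\frac{(\lambda_y|A)\otimes(\lambda_y|A)}{\lambda_y(A)}\,d\nu(y),$$
where the integrand is $0$ when $\lambda_y(A)=0$. This is the relative product of $\lambda|A$ with itself over $F$. It depends only on $\lambda|A$ and on the $\sigma$-algebra that $F$ generates on $A$. Put $\mu=\mu_K$.

If $\lambda_y(A)=a$, the integrands of $\mu$ and $\mu_A$ differ in total variation norm by $(1-a^2)+a(1-a)\le3(1-a)$. Hence
$$\|\mu-\mu_A\|\le3\lambda(K\setminus A).$$
Fix $\gamma\in Q$ and let $A=D\cap\gamma^{-1}D$. By (2) for $\gamma$ and $\gamma^{-1}$, the maps $F$ and $F\circ\gamma$ generate the same $\sigma$-algebra on $A$. Thus $\gamma_*\mu_A=\mu_{\gamma A}$. Both $A$ and $\gamma A$ have measure greater than $1-2\delta$, so
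$$\|\gamma_*\mu-\mu\|\le12\delta.$$

*Step 3. Applying (T).*

Let $\rho=\sum_{\gamma\in\Gamma}c_\gamma\,\gamma_*\mu$, with positive summable weights. This measure is quasi-invariant. In the associated unitary representation on $L^2(\rho)$, the unit vector $\xi=\sqrt{d\mu/d\rho}$ satisfies
$$\|\gamma\xi-\xi\|^2\le\|\gamma_*\mu-\mu\|<\varepsilon^2\qquad(\gamma\in Q).$$
So the closed span of $\Gamma\xi$ contains a nonzero invariant vector $\eta$, which cannot be orthogonal to $\xi$. Then $|\eta|^2\rho$ is a finite invariant measure that is not singular to $\mu$. By Step 1, one of two cases occurs.

Suppose first that $\mu$ is not singular to $\lambda\otimes\lambda$. Since $\mu$ concentrates on $\{(x,x'):f(x)=f(x')\}$, this set has positive product measure. So some fibre of $f$ has positive measure. By ergodicity, $f$ has constant degree a.e.

Otherwise $\mu$ gives positive measure to the diagonal. Then
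$$P=\{x\in K_0:\lambda_{F(x)}(\{x\})>0\}$$
has positive measure. A probability measure has countably many atoms, so $F$, and hence $f$, is countable-to-one on $P$. Turing degrees are countable, so $f$ is countable-to-one on the conull set $\Gamma P$. ∎

## 4. Exact uniformity on a large set

In Sections 4–6, $f$ is as in Theorem B.

**Normalization.** Restrict to an invariant conull Borel set $X\subseteq\mathbb T^4$ on which all coordinates are irrational, $f$ is Borel and countable-to-one, and the degree of $f$ is constant on orbits. The action on $X$ is computable in terms of binary expansions.

By the Lusin–Novikov theorem, partition $X$ into Borel sets $X_n$ on which $f$ is injective. For $x\in X_n$, prefix to $f(x)$ the first eight binary digits of each coordinate of $x$, followed by $0^n1$. This does not change degrees. We may therefore assume:

- $f$ is injective;
- the first $32$ bits of $f(x)$ give $x$ to within $2^{-8}$.

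Distances on tori are measured in the maximum metric.

**Spectral gap.** For a finite list $S$ of group elements, put
$$P_S\varphi(x)=\frac1{|S|}\sum_{s\in S}\varphi(sx).$$
By the Fourier transform, each factor $\mathrm{SL}_2(\mathbb Z)$ acts on the mean-zero space $L^2_0(X)$ as a permutation representation on the nonzero integer $2\times2$ matrices. Each stabilizer fixes a nonzero integer vector, and so is abelian. A nonamenable group acting with amenable stabilizers has no almost invariant vectors in the corresponding $\ell^2$ space.

Consequently, if $S$ is a finite symmetric generating set of either factor and $1\in S$, then $P_S$ has norm less than $1$ on $L^2_0(X)$. In particular, each factor acts ergodically.

Write $x=(x_1,x_2)$ in columns. The right factor is generated by the maps
$$u(x_1,x_2)=(x_1+x_2,x_2),\qquad v(x_1,x_2)=(x_1,x_2+x_1).$$
Put $H=\{1,u^{\pm1},v^{\pm1}\}$, and fix a rational $\theta<1$ bounding the norm of $P_H$ on $L^2_0(X)$.

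**Lemma 4.1.** *There are a Borel set $R\subseteq X$ with $\lambda(R)\ge0.99$ and functionals $\Psi_w$, with indices computable from the word $w$ over $H$, such that*
$$x\in R\ \text{ and }\ wx\in R\quad\Longrightarrow\quad\Psi_w(f(x))=f(wx).$$

*Proof.* By listing all words of a sufficiently large length in generators of the left factor, choose $S=(s_1,\dots,s_N)$ in that factor such that $P_S$ has norm at most $1/30$ on $L^2_0(X)$. Each $s_i$ commutes with each word over $H$.

For a Borel set $B$, let $M(B)=\{x:P_S1_B(x)\ge1/4\}$. If $\lambda(B)\le1/8$, Chebyshev's inequality gives
$$\lambda(M(B))\le\frac{64}{900}\lambda(B)\le\frac{\lambda(B)}{10}. \tag{3}$$

By Lemma 2.2, there are functionals $\Phi_{i,a}$ and $\Phi_i'$, for $i\le N$ and $a\in H$, and a Borel set $B_0$ with $\lambda(B_0)<1/200$, such that for all $x\notin B_0$,
$$\Phi_{i,a}(f(x))=f(s_iax),\qquad\Phi_i'(f(s_ix))=f(x).$$
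Define
$$B_{n+1}=B_0\cup\bigcup_{a\in H}a^{-1}M(B_n).$$
These sets increase. Since $|H|=5$, (3) gives $\lambda(B_n)\le1/100$ by induction. Put $R=X\setminus\bigcup_nB_n$. Because $S$ is finite and the $B_n$ increase, we have:

$(*)$ If $x\in R$ and $a\in H$, then fewer than $N/4$ indices $i$ satisfy $s_iax\notin R$.

Let $\Psi_\varnothing$ be the identity. If $w=w'a$ with $a\in H$, define $\Psi_w(y)(m)$ by running in parallel the $N$ computations
$$(\Phi_i'\circ\Psi_{w'}\circ\Phi_{i,a})(y)(m).$$
Output a value once more than $N/2$ of them have returned it.

We verify the conclusion by induction on the length of $w$. Suppose $x,wx\in R$. Apply $(*)$ to $(x,a)$ and to $(wx,1)$. For more than $N/2$ indices $i$, both $s_iax$ and $w's_iax=s_iwx$ lie in $R$. For these $i$, the three functionals successively compute
$$f(x)\longmapsto f(s_iax)\longmapsto f(s_iwx)\longmapsto f(wx).$$
So the majority vote returns $f(wx)$. ∎

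Fix $R$ and $(\Psi_w)$ as in the lemma.

## 5. What a single value of $f$ computes

**Proposition 5.1.** *For a.e. $x$, we have $x\le_T f(x)$.*

*Proof.* Let $Z$ be the set of $x\in R$ such that, for both $a=u$ and $a=v$,
$$\#\{n<k:a^nx\notin R\}\le k/10\qquad\text{for all }k\ge1.$$
The maximal ergodic inequality gives $\lambda(Z)\ge0.99-0.1-0.1>0$.

Fix $x\in Z$ and $j\ge0$. The first column of $u^nx$ is $x_1+nx_2$. For each $n<2^j$, try to read the approximate first columns from the prefixes of
$$\Psi_{u^{n+2^j}}(f(x))\quad\text{and}\quad\Psi_{u^n}(f(x)),$$
and subtract them. For at least $4/5$ of these $n$, both $u^nx$ and $u^{n+2^j}x$ lie in $R$. Each such $n$ yields an estimate within $2^{-7}$ of $2^jx_2$. Call these estimates good.

Wait for an estimate $q_j$ such that more than half of all $n<2^j$ have produced estimates within $2^{-6}$ of $q_j$. Any good estimate eventually qualifies, so the search ends. The majority found includes a good estimate, so
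$$d(q_j,2^jx_2)<2^{-5}.$$
The sequence $(q_j)$ is computable from $f(x)$.

Given $j$, search for a rational $t\in\mathbb T^2$ with $d(2^it,q_i)<2^{-5}$ for all $i\le j$. Such a $t$ exists, because $x_2$ satisfies these open conditions. Then $d(2^i(t-x_2),0)<2^{-4}$ for all $i\le j$. Doubling multiplies any distance to $0$ below $1/4$ by exactly $2$, so $d(t,x_2)<2^{-j-4}$.

Hence $f(x)$ computes $x_2$. Using $v$, it also computes $x_1$. The set $\{x\in X:x\le_T f(x)\}$ is invariant and contains $Z$, so it is conull. ∎

**Proposition 5.2.** *For a.e. pair $(x,z)$, we have $f(z)\le_T f(x)\oplus z$.*

*Proof.* We use the points $wx$ as samples from which to learn $f$. For $m\in\omega$ and $i\in\{0,1\}$, put
$$L_{m,i}=\{z\in R:f(z)(m)=i\},\qquad U_{m,i}=L_{m,i}\cup(X\setminus R).$$

List effectively all triples $(m,i,C)$ with $C\subseteq2^\omega$ clopen. For the $t$-th triple, compute a length $\ell$ with $\theta^{2\ell}\le2^{-t}16^{-m}$. For every Borel set $A$, Chebyshev's inequality gives
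$$\lambda\{x:|P_H^\ell1_A(x)-\lambda(A)|\ge4^{-m}\}\le2^{-t}.$$
By the Borel–Cantelli lemma, a.e. $x$ has the following property for all sufficiently large $m$ and all $i,C$:

$(**)$ For $A=C\setminus L_{m,i}$ and for $A=C\setminus U_{m,i}$, the proportion of words $w\in H^\ell$ with $wx\in A$ differs from $\lambda(A)$ by less than $4^{-m}$.

Fix such an $x\in R$ with $x\le_T f(x)$. Say that $w\in H^\ell$ *objects* to $(m,i,C)$ if $wx\in C$ and $\Psi_w(f(x))(m)$ does not converge to $i$. Say that $C$ is *accepted* for $(m,i)$ if the proportion of objecting words is less than $2\cdot4^{-m}$. Not objecting is a c.e. condition relative to $f(x)$, so acceptance is uniformly c.e. in $f(x)$.

By Lemma 4.1, every $w$ with $wx\in C\setminus U_{m,i}$ objects, and every objecting $w$ has $wx\in C\setminus L_{m,i}$. So for large $m$, $(**)$ gives
$$\lambda(C\setminus L_{m,i})\le4^{-m}\ \Longrightarrow\ C\text{ is accepted}\ \Longrightarrow\ \lambda(C\setminus U_{m,i})<3\cdot4^{-m}. \tag{4}$$

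Build an open set $V_{m,i}$, starting from the empty set. Go through the accepted sets $C$ as they are enumerated. Add $C$ if doing so increases the measure by at least $2^{-m}$. The sets $V_{m,i}$ are uniformly $\Sigma^0_1$ in $f(x)$.

At most $2^m$ sets are added. Hence for large $m$, (4) yields
$$\lambda(V_{m,i}\setminus U_{m,i})\le3\cdot2^{-m}.$$
Also, some clopen $C$ satisfies $\lambda(C\triangle L_{m,i})\le4^{-m}$. By (4) it is accepted. Whether or not it is added, $\lambda(C\setminus V_{m,i})<2^{-m}$. Therefore
$$\lambda(L_{m,i}\setminus V_{m,i})\le2\cdot2^{-m}.$$

These bounds are summable. So for a.e. $z\in R$ and all sufficiently large $m$,
$$z\in V_{m,i}\iff f(z)(m)=i.$$
For such $z$, the oracle $f(x)\oplus z$ computes all but finitely many bits of $f(z)$, and hence computes $f(z)$.

The set of pairs satisfying the proposition is Borel and contains almost all of $R\times R$. It is invariant under the group in each coordinate separately, so it is conull. ∎

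## 6. Extracting a continuous degree

Proposition 5.2 gives an algorithm for $f$ relative to each typical value $f(x)$. We now replace these algorithms by a single object that does not depend on $x$.

**Lemma 6.1.** *There are a Borel set $G\subseteq X$ with $\lambda(G)>0.9$ and a two-oracle functional $\Theta$ such that $\Theta(f(x),z)=f(z)$ for all $x,z\in G$.*

*Proof.* By Proposition 5.2 and Lemma 2.2, there is a functional $\Phi$ for which
$$W=\{(x,z):\Phi(f(x),z)=f(z)\}$$
has measure greater than $0.999$. Let $G$ be the set of points at which both sections of $W$ have measure greater than $0.9$. Markov's inequality gives $\lambda(G)\ge0.98$.

Let $\Theta(y,z)(m)=i$ when the open set
$$\{t:\Phi(\Phi(y,t),z)(m)=i\}$$
has measure greater than $1/2$. This defines a Turing functional. If $x,z\in G$, the set of $t$ with $(x,t)\in W$ and $(t,z)\in W$ has measure greater than $0.8$. So $\Theta(f(x),z)=f(z)$. ∎

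A *rule* is a triple $(\sigma,m,i)\in2^{<\omega}\times\omega\times2$. We code rules by natural numbers. For a set $A$ of rules and $z\in2^\omega$, put
$$A[z]=\{(m,i):(\sigma,m,i)\in A\text{ for some }\sigma\prec z\}.$$
Call $A$ *sound* if $A[z]\subseteq\widehat{f(z)}$ for all $z\in G$. Call it *exact* if $A[z]=\widehat{f(z)}$ for all $z\in G$.

**Lemma 6.2.** *There are an exact set $A$ and an enumeration operator $\Delta$ such that $\Delta(\widehat{f(x)})=A$ for every $x\in G$.*

*Proof.* Say that $D\subseteq\omega\times2$ *supports* $(\sigma,m,i)$ if there is a finite string $\tau$ with $\hat\tau\subseteq D$ such that $\Theta(\tau,\sigma)(m)$ converges to $i$, using only these strings. For rational $q$, define the enumeration operator
$$I_q(B)=\bigl\{r:\lambda\{t:B[t]\text{ supports }r\}>q\bigr\}.$$
If $B$ is sound and $q\ge1/4$, then $I_q(B)$ is sound. Indeed, each of its rules is supported by $\widehat{f(t)}$ for some $t\in G$, and Lemma 6.1 applies.

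For $x\in G$, let $B_x$ be the set of rules supported by $\widehat{f(x)}$. It is exact by Lemma 6.1. Put $A_x=I_{1/2}(B_x)$, which is sound.

In fact $A_x$ is exact. Fix $z\in G$ and $m$. For every $t\in G$, the set $B_x[t]=\widehat{f(t)}$ supports $(\sigma,m,f(z)(m))$ for all sufficiently long $\sigma\prec z$. So one such $\sigma$ works for a set of $t$ of measure greater than $1/2$.

Now let $x,x'\in G$ and $r\in A_{x'}$. The set of $t\in G$ such that $\widehat{f(t)}$ supports $r$ has measure greater than $0.4$. For these $t$ we have $A_x[t]=\widehat{f(t)}$. Hence
$$A_{x'}\subseteq I_{1/4}(A_x). \tag{5}$$

Let $A$ be the least set containing $A_x$ and closed under $I_{1/4}$. By (5) and symmetry, $A$ does not depend on $x\in G$. It is obtained by iterating $B\mapsto B\cup I_{1/4}(B)$ through $\omega$ steps. So it is sound, and since it contains $A_x$, it is exact. The passage from $\widehat{f(x)}$ to $A$ is a single enumeration operator. ∎

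**Lemma 6.3.** *The set $A$ satisfies $A\equiv_e C_h$ for some $h$.*

*Proof.* For a set $B$ of rules, let
$$N(B)=\{z:(m,0),(m,1)\in B[z]\text{ for some }m\}.$$
Let $T$ be the tree of binary strings $\beta$ such that:

- $\beta(r)=1$ for every $r\in A$ with $r<|\beta|$;
- $\lambda(N(\beta^{-1}(1)))\le0.1$.

The second condition is decidable, so $2^{<\omega}\setminus T\le_e A$. The paths through $T$ are the sets $B\supseteq A$ with $\lambda(N(B))\le0.1$. The set $A$ is one of them, since $N(A)$ is disjoint from $G$.

Let $B$ be any path. For $z\in G\setminus N(B)$, the set $B[z]$ contains $\widehat{f(z)}$ and is single-valued. So $B[z]=\widehat{f(z)}$, and $\Delta(B[z])=A$. These $z$ form a set of measure greater than $0.8$. Therefore
$$A=\bigl\{r:\lambda\{z:r\in\Delta(B[z])\}>1/2\bigr\},$$
which is c.e. in $B$. Now apply (Cod). ∎

**Proof of Theorem B.** For $z\in G$ we have $\widehat{f(z)}=A[z]\le_e\hat z\oplus A$ and $A\le_e\widehat{f(z)}$. Together with Proposition 5.1 and Lemma 6.3, this gives
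$$\widehat{f(z)}\equiv_e\hat z\oplus C_h$$
for a.e. $z\in G$. This property of $z$ is invariant, so it holds a.e. Now apply (1). ∎

**Proof of Theorem A.** If case 1 fails, then $f$ is countable-to-one on a conull set by Proposition 3.1. The action in Theorem B preserves measure and, off a null set, Turing degree. So Theorem B gives case 2. The cases are exclusive because $J_h(x)\ge_T x$. The last assertion follows from (1) and Lemma 2.1. ∎

## 7. Consequences

**Proof of Corollary C.** Suppose there is a reduction on a Borel set of positive measure. Extend it to the saturation of that set by first moving each point into the set, using the first group element that does so. By ergodicity, we obtain a Borel reduction $f$ on a conull set. It is countable-to-one.

The action in Theorem B is by elements of $\mathrm{SL}_4(\mathbb Z)$, so $f(x)\equiv_T J_h(x)$ a.e. Fix a nonzero rational point $b\in\mathbb T^4$. Since $x+b\equiv_T x$ a.e., we have $f(x+b)\equiv_T f(x)$ a.e. So $x+b$ lies in the orbit of $x$ for a.e. $x$. But for each $g\in\mathrm{SL}_4(\mathbb Z)$, the set $\{x:gx=x+b\}$ is null. This is a contradiction. ∎

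The next lemma uses a bit-flipping argument that also appears in [16].

**Lemma 7.1.** *Let $f$ be Borel and Turing invariant, and put $g(x)=f(p\oplus x)$. If $g$ falls under case 2 of Theorem A, then $g(x)\ge_T p\oplus x$ a.e.*

*Proof.* Bitwise addition of $p$ preserves measure, and $g(x+p)\equiv_T g(x)$. So for a.e. $x$, the value $g(x)$ computes both $x$ and $x+p$. ∎

**Proof of Corollary D.** The function $g(x)=f(p\oplus x)$ is countable-to-one, so $g(x)\equiv_T J_h(x)$ a.e. for some $h$. By Lemma 7.1, $g(x)\ge_T p\oplus x$ a.e.

Split the bits of $x$ into columns, so that $x=(x_n)\in\mathbb T^\omega$, and put $x^*=(x_n+h_n/2)_n$. The map $x\mapsto x^*$ preserves measure, and
$$\hat x\oplus C_h\equiv_e\widehat{x^*}\oplus C_h\quad\text{a.e.}$$
Thus $g(x)\equiv_T g(x^*)$ a.e. Since $f$ is a reduction, $p\oplus x\equiv_T p\oplus x^*$ a.e. The set $C_h$ is c.e. in $x\oplus x^*$, hence in $p\oplus x$. By (1), $g(x)\le_T p\oplus x$ a.e. ∎

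Corollary D recovers the two recent theorems mentioned in the introduction. First, any two Borel reductions of $\equiv_T$ to itself agree in degree a.e. So two disjoint copies of $\equiv_T$ cannot reduce to one, which is the main theorem of [16].

Second, Slaman and Woodin [14] showed that every automorphism $\pi$ of the Turing degrees is induced by a Borel function. Corollary D then gives, for every degree $\mathbf p$ and a.e. $\mathbf x$,
$$\pi(\mathbf p)\vee\mathbf x=\pi(\mathbf p\vee\mathbf x)=\mathbf p\vee\mathbf x.$$
Lemma 2.1 yields $\pi(\mathbf p)=\mathbf p$, which is the theorem of [10].

**Proof of Corollary E.** We use the following consequence of Popa's cocycle superrigidity theorem, due to Thomas [18].

> Let $G=\mathrm{SL}_3(\mathbb Z)\times S$ with $S$ countable. Let $E_G$ be the shift relation on the free part of $2^G$, with the fair-coin measure. Suppose there is a Borel homomorphism from $E_G$ to the orbit relation of a free Borel action of a countable group $G'$ which does not send a conull set into one orbit. Then there is a homomorphism $G\to G'$ with finite kernel.

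For a set $A$ of primes, put
$$G_A=\mathrm{SL}_3(\mathbb Z)\times\bigoplus_{p\in A}\bigoplus_{n\in\omega}\mathbb Z/p\mathbb Z.$$
Let $E$ be the relation of Corollary C, restricted to its conull free part. The relation $F_A=E\times E_{G_A}$ comes from a free, ergodic, measure-preserving action of $\mathrm{SL}_4(\mathbb Z)\times G_A$. Let $W_A$ be the disjoint union of $F_A$ and $\equiv_T$. It is weakly universal, because $\equiv_T$ contains a universal countable Borel equivalence relation [7].

Suppose $W_A$ Borel reduces to $W_B$. By ergodicity, an invariant conull part of $F_A$ is mapped entirely into $\equiv_T$ or entirely into $F_B$. In the first case, fixing a typical second coordinate contradicts Corollary C.

In the second case, fix a typical first coordinate, and extend the resulting map by a constant off an invariant conull set. The quoted theorem gives a homomorphism
$$G_A\to\mathrm{SL}_4(\mathbb Z)\times G_B$$
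with finite kernel. Suppose $p\in A\setminus B$. The infinite group $\bigoplus_n\mathbb Z/p\mathbb Z$ maps trivially to the abelian factor of $G_B$. It has finite image in the virtually torsion-free group $\mathrm{SL}_4(\mathbb Z)\times\mathrm{SL}_3(\mathbb Z)$. So the kernel is infinite, a contradiction.

Thus $A\subseteq B$. To finish, take continuum many sets of primes, none contained in another. ∎

**Proof of Theorem F.** Let $S_a$ and $S_b$ be the sets of $p$ satisfying the conditions in (a) and (b), respectively. They are Borel and Turing invariant. They are disjoint, because $f(p)$ computes only countably many reals.

Fix any $q$, and apply Theorem A to $g(y)=f(q\oplus y)$. If $g$ has constant degree a.e., then $g(y\oplus x)\equiv_T g(y)$ for a.e. $(y,x)$. By Fubini's theorem, $q\oplus y\in S_b$ for a.e. $y$.

Otherwise, (1) gives $g(y\oplus x)\equiv_T g(y)\oplus x$ for a.e. $(y,x)$, and Lemma 7.1 gives $g(y)\ge_T q\oplus y$ a.e. So $q\oplus y\in S_a$ for a.e. $y$.

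Hence $S_a\cup S_b$ meets every cone. Martin's cone theorem [8] says that a Borel Turing-invariant set contains a cone or is disjoint from one. Since any two cones intersect in a cone, exactly one of $S_a$ and $S_b$ contains a cone.

All the arguments above need only dependent choice. Under $\mathsf{ZF+DC+AD}$, every function is measurable and the cone theorem holds for every Turing-invariant set. The same proofs therefore apply to all Turing-invariant functions. ∎
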